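\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pD}{{}^{\mathrm p}\!D^{\geq 0}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title[Sums of squares and Pythagoras numbers]{Sums of squares, unions of hyperplanes and Pythagoras numbers}
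\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A nonnegative real polynomial in $n\geq 2$ variables is a sum of $2^n$ squares of rational functions, and it has been known since 1971 that $n+2$ squares can be necessary. We raise this lower bound to $2n$: a very general positive polynomial of degree at least $16(n-1)$ is not a sum of $2n-1$ squares. More generally, every formally real function field of transcendence degree $n$ over $\R$ has Pythagoras number at least $2n$. The proof specializes the polynomial to minus the square of a product of linear factors, and applies a Borsuk--Ulam theorem for generically finite covers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Artin \cite{Artin} solved Hilbert's 17th problem by showing that a nonnegative polynomial $f\in\R[x_1,\dots,x_n]$ is a sum of squares of rational functions. Pfister \cite{Pfister67} proved that $2^n$ squares suffice, and asked how many are really needed \cite[\S4, Problem 1]{PfisterICM}. The classical lower bounds come from two examples. Cassels \cite{Cassels} showed that
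\begin{equation}
1+x_1^2+\dots+x_n^2
\end{equation}
is not a sum of $n$ squares. Cassels, Ellison and Pfister \cite{CEP} showed that the Motzkin polynomial
\begin{equation}
M=1+x_1^2x_2^4+x_1^4x_2^2-3x_1^2x_2^2
\end{equation}
is not a sum of three squares. By the method of Cassels, $M+x_3^2+\dots+x_n^2$ is then not a sum of $n+1$ squares. In terms of the Pythagoras number $p$, this gives
\begin{equation}\label{classical}
n+2\leq p(\R(x_1,\dots,x_n))\leq 2^n\qquad (n\geq2).
\end{equation}
To our knowledge these are the best bounds in the literature; see \cite[p.~97]{PfisterBook} and \cite{Benoist17,BenoistEMS}. For an arbitrary formally real function field of transcendence degree $n$, the known lower bound is $n+1$. It is due to Kucharz over a real closed ground field and to Grimm in general; see \cite{Grimm}.

Colliot-Th\'el\`ene \cite{CT} gave a second proof of the case $n=2$. A representation of $f$ by three squares produces an extra divisor class on the double plane
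\begin{equation}\label{double}
w^2+f=0,
\end{equation}
and the Noether--Lefschetz theorem excludes such a class if $f$ is very general of degree at least $6$. Benoist \cite{Benoist17} studied the varieties (\ref{double}) in higher dimension, and improved Pfister's bound for polynomials of low degree.

In this paper we replace $n+2$ in (\ref{classical}) by $2n$, and prove the same bound for all formally real function fields over $\R$. So the classical lower bound is not optimal for any $n\geq3$. As in \cite{CT}, we use a very general polynomial and the double cover (\ref{double}). The place of Hodge theory is taken by an argument of Borsuk--Ulam type.

Here is the outline. Suppose that all polynomials in some open set are sums of $m$ squares, with bounded degrees. The representations then form a family over a generically finite cover $T$ of the space of polynomials. The family defines a mod $2$ cohomology class $\xi$ of degree $m$ on $T$. We restrict it to the polynomials
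\begin{equation}\label{special}
f=-(\ell_1\ell_2\cdots\ell_q)^2,\qquad q=2^a,\quad \deg\ell_i\leq1,
\end{equation}
and let $(\Z/2)^a$ permute the factors simply transitively. Let $\eta$ be the Euler class of the reduced regular representation of this group. We know nothing about the ramification of $T$, but Section \ref{BU} shows that $\eta\xi\neq0$ for every $T$. Sections \ref{gysin} and \ref{unions} show that $\eta\xi=0$ if $m\leq2n-1$. The two statements are combined in Section \ref{squares}. Section \ref{applications} gives explicit examples and applications to other fields.

We begin by fixing notation.

\subsection{Pythagoras number and level}
\begin{enumerate}
\item The \emph{Pythagoras number} $p(K)$ of a field $K$ is the least $p$ such that each sum of squares in $K$ is a sum of $p$ squares.
\item The \emph{level} of $K$ is the least number of squares with sum $-1$. If $-1$ is not a sum of squares, $K$ is \emph{formally real}.
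\item We write $V_d$ for the affine space of polynomials of degree at most $d$ in $x_1,\dots,x_n$. Its dimension is $\binom{n+d}{n}$.
\item A property holds for \emph{very general} $f\in V_d(\R)$ if it holds outside a countable union of proper algebraic subsets.
\end{enumerate}

\subsection{Cohomology}
A \emph{variety} is a separated scheme of finite type over $\R$, not necessarily reduced or irreducible. Sheaves are \'etale sheaves of modules over $\Lambda=\Z/2$, and $H^k(Y)$ means $H^k_{\text{\'et}}(Y,\Lambda)$. Tate twists of $\Lambda$ are trivial and are omitted. We write $\omega\in H^1(\R)$ for the class of $-1$, and also for its pullback to any $\R$-scheme. If $R\supset\R$ is real closed, then $H^*(R)$ is the polynomial ring $\Lambda[\omega]$. So no power of $\omega$ vanishes on a scheme with an $R$-point.

\subsection{Statement of the theorem}
Throughout the paper $n\geq2$. In the following statements, $q$ is the least power of $2$ greater than $4n-4$. Note that $2q\leq16(n-1)$.

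\begin{thm}\label{main}
Let $K$ be a formally real field, finitely generated over $\R$, with transcendence basis $x_1,\dots,x_n$.
\begin{enumerate}
\item If $d\geq2q$, a very general $f\in V_d(\R)$ is not a sum of $2n-1$ squares in $K$.
\item We have $p(K)\geq2n$. In particular
\[
p(\R(x_1,\dots,x_n))\geq 2n.
\]
\end{enumerate}
\end{thm}

\begin{rem}
For $n=2$ the bound agrees with Pfister's upper bound, so $p(K)=4$ for all such $K$. For $n\geq3$ we do not determine $p(K)$, and we prove nothing about the upper bound in (\ref{classical}).
\end{rem}

For the rational function field the genericity condition can be made explicit. This leads to lower bounds for some related fields.

\begin{thm}\label{main2}
Let $d\geq 2q$ be even.
\begin{enumerate}
\item Let $k$ be a formally real field. If the $\binom{n+d}{n}$ coefficients of $f\in V_d(k)$ are algebraically independent over $\Q$, then $f$ is not a sum of $2n-1$ squares in $k(x_1,\dots,x_n)$. If $k$ has transcendence degree at least $\binom{n+d}{n}$ over $\Q$, then $p(k(x_1,\dots,x_n))\geq2n$.
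\item The fraction field of $\R[[x_0,\dots,x_n]]$ has Pythagoras number at least $2n$.
\item Every field $K$ as in Theorem \ref{main} has a quadratic extension whose level is finite and greater than $n$.
\end{enumerate}
\end{thm}

\section{Generically finite covers and a Borsuk--Ulam theorem}\label{BU}

We first show that certain equivariant classes of low degree survive on every generically finite cover of an affine space. The data for this section are as follows.
\begin{enumerate}
\item $V$ and $W$ are finite dimensional real vector spaces, viewed as varieties. A finite group $E$ acts linearly on $W$, and $\phi\colon W\to V$ is an $E$-invariant morphism with $\phi(0)=0$.
\item $Z\subset W$ is an $E$-stable closed subset of codimension at least $c$, and $E$ acts freely on $W^\circ=W\setminus Z$.
\item The field $\R(V)$ is ordered so that the linear coordinates on $V$ are infinitesimal with respect to $\R$. Its real closure is $R$.
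\item $T$ is an integral variety and $\tau\colon T\to V$ is proper and dominant. The function field of $T$ is a finite extension of $\R(V)$ contained in $R$.
\end{enumerate}
Put
\begin{equation}\label{base}
\widetilde B=T\times_VW^\circ,\qquad B=T\times_V(W^\circ/E).
\end{equation}
Then $\widetilde B\to B$ is an $E$-torsor, so $H^*(B)$ is an algebra over the group cohomology $H^*(E)=H^*(E,\Lambda)$.

\begin{lem}\label{depth}
Let $j\colon U\to V$ be an \'etale morphism of varieties and let $\cA=Rj_*\Lambda$. Then $H^k_Z(W,\phi^*\cA)=0$ for $k<c$.
\end{lem}

\begin{proof}
Let $i_Z$ be the inclusion of $Z$. It is enough to show that $i_Z^!\phi^*\cA$ has no cohomology sheaves in degrees less than $c$, and this can be checked over $\CC$. Let $\pD$ be the nonnegative part of the middle perverse $t$-structure. It is preserved by the following functors \cite[2.2.5, 4.2.4, 4.1.10]{BBD}:
\begin{enumerate}
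\item[(a)] $R\psi_*$ and $\psi^!$, for $\psi$ quasi-finite;
\item[(b)] $\psi^*[r]$, for $\psi$ smooth of relative dimension $r$;
\item[(c)] $i^*[-1]$, for $i$ the inclusion of the zero locus of one regular function.
\end{enumerate}
Let $N=\dim V$ and $N'=\dim W$. As $U$ is smooth of dimension $N$, (a) gives $\cA[N]\in\pD$. By (b), the pullback of $\cA[N+N']$ to $W\times V$ lies in $\pD$. The graph of $\phi$ is cut out by $N$ functions, so applying (c) $N$ times gives $\phi^*\cA[N']\in\pD$. By (a) again, $i_Z^!\phi^*\cA[N']\in\pD$. An object of $\pD$ on $Z$ has no cohomology sheaves in degrees less than $-\dim Z$. Since $N'-\dim Z\geq c$, the lemma follows.
\end{proof}

\begin{thm}\label{nonvanishing}
Let $\xi\in H^m(T)$ be a class that equals $\omega^m$ at the generic point of $T$. Let $\eta\in H^r(E)$ be nonzero. If $m+r<c$, then
\[
\eta\cdot\xi|_B\neq0\quad\text{in }H^{m+r}(B).
\]
\end{thm}

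\begin{proof}
Choose a dense open subset $U\subset T$ such that $j=\tau|_U$ is \'etale and $\xi|_U=\omega^m$. Put $\cA=Rj_*\Lambda$. The restriction morphism $R\tau_*\Lambda\to\cA$ sends $\xi$ to
\[
\alpha=\omega^m\in H^m(U)=H^m(V,\cA).
\]
Since $\phi$ is invariant, complexes pulled back from $V$ to $W$ are $E$-equivariant. Write $H_E^*$ for equivariant \'etale cohomology. Proper base change for $\tau$ gives the equality in the following diagram of $H^*(E)$-linear maps:
\begin{equation}\label{chain}
H^*(B)=H_E^*(W^\circ,\phi^*R\tau_*\Lambda)\longrightarrow H_E^*(W^\circ,\phi^*\cA)\longleftarrow H_E^*(W,\phi^*\cA).
\end{equation}
The classes $\xi|_B$ on the left and $\phi^*\alpha$ on the right have the same image. By Lemma \ref{depth} and the Hochschild--Serre spectral sequence, the equivariant cohomology of $\phi^*\cA$ with support in $Z$ vanishes in degrees less than $c$. So the right arrow in (\ref{chain}) is injective in degree $m+r$. It remains to show that $\eta\cdot\phi^*\alpha\neq0$ on $W$.

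We restrict to the origin of $W$. The group $E$ acts trivially on this point and on the complex $(\phi^*\cA)|_0=\cA|_0$. Hence the restriction of our class is
\[
\eta\otimes\alpha|_0\in H^*(E)\otimes H^*(\Spec\R,\cA|_0).
\]
Let $V^h$ be the spectrum of the henselization of $\cO_{V,0}$. Then
\[
H^m(\Spec\R,\cA|_0)=H^m(V^h,\cA)=H^m(U\times_VV^h),
\]
and $\alpha|_0$ corresponds to $\omega^m$. The convex hull of $\R$ in the real closed field $R$ is a henselian valuation ring. It dominates $\cO_{V,0}$ by assumption (3). So $\Spec R\to V$ factors through $V^h$. By assumption (4) it also factors through $U$. Thus $U\times_VV^h$ has an $R$-point, and $\alpha|_0\neq0$.
\end{proof}

\begin{rem}
Lemma \ref{depth} is a local cohomological form of the connectedness theorems surveyed by Fulton and Lazarsfeld \cite{FL}. The use of perverse sheaves to control all finite covers at once appears in Bhatt's work on absolute integral closures \cite{Bhatt}. The classical Borsuk--Ulam theorem was applied to sums of squares by Dai, Lam and Peng \cite{DLP}, who computed levels of rings. In that setting there are no denominators. Handling denominators is the purpose of the next two sections.
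\end{rem}

\section{Gysin maps and components of fibers}\label{gysin}

We now refine the Gysin map of a family of cycles, so that it keeps track of the irreducible components of the fibers. We use the following conventions.
\begin{enumerate}
\item $B$ is any variety, and $s\colon\XX\to B$ is a smooth morphism of varieties, of pure relative dimension $n$.
\item For a sheaf or complex $\cG$ on $B$, we write $H^k(\XX,\cG)$ for $H^k(\XX,s^*\cG)$.
\item A \emph{family} is a morphism of varieties $\sigma\colon\Sigma\to B$ whose fibers have dimension at most $n$.
\end{enumerate}

For a family $\Sigma$, the complex $R\sigma_!\Lambda$ lies in degrees at most $2n$. Put
\[
\cT(\Sigma)=R^{2n}\sigma_!\Lambda.
\]
The stalk of $\cT(\Sigma)$ at a geometric point $b$ has a basis indexed by the $n$-dimensional irreducible components of $\Sigma_b$. It follows that for an open subset $\Sigma'\subset\Sigma$ the sequence
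\begin{equation}\label{openclosed}
0\to\cT(\Sigma')\to\cT(\Sigma)\to\cT(\Sigma\setminus\Sigma')\to0
\end{equation}
is exact. A proper morphism of families $\nu\colon\Sigma^+\to\Sigma$ induces a map $\nu^*\colon\cT(\Sigma)\to\cT(\Sigma^+)$, compatible with (\ref{openclosed}). If $\sigma$ is flat, there is a trace map $\tr\colon\cT(\Sigma)\to\Lambda$, compatible with base change and with open immersions \cite[XVIII, 2.9]{SGA4}.

Suppose that $\sigma=s\circ\pi$ with $\pi\colon\Sigma\to\XX$ proper. For each sheaf $\cG$ on $B$, Poincar\'e duality for $s$ \cite[XVIII, 3.2.5]{SGA4} gives bijections
\begin{equation}\label{duality}
\Hom(R\pi_*\Lambda,s^*\cG)=\Hom(R\sigma_!\Lambda[2n],\cG)=\Hom(\cT(\Sigma),\cG).
\end{equation}
Explicitly, one applies $R^{2n}s_!$ to a morphism on the left and composes with the trace $R^{2n}s_!s^*\cG\to\cG$.

\begin{defn}
Let $\gamma_\Sigma\colon R\pi_*\Lambda\to s^*\cT(\Sigma)$ correspond to the identity of $\cT(\Sigma)$ under (\ref{duality}). It induces maps
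\[
\gamma_\Sigma\colon H^m(\Sigma)\to H^m(\XX,\cT(\Sigma)).
\]
If $\Sigma$ is flat over $B$, the \emph{Gysin map} is $\pi_!=\tr\circ\gamma_\Sigma\colon H^m(\Sigma)\to H^m(\XX)$.
\end{defn}

\begin{lem}\label{formal}
Let $\rho\in H^m(\Sigma)$.
\begin{enumerate}
\item The maps $\gamma_\Sigma$ and $\pi_!$ commute with base change on $B$.
\item Let $\XX'\subset\XX$ be open and $\Sigma'=\pi^{-1}(\XX')$. The class $\gamma_{\Sigma'}(\rho|_{\Sigma'})\in H^m(\XX',\cT(\Sigma'))$ is sent to $\gamma_\Sigma(\rho)|_{\XX'}$ by $\cT(\Sigma')\to\cT(\Sigma)$.
\item If $\nu\colon\Sigma^+\to\Sigma$ is a proper morphism of families, then $\gamma_\Sigma(\rho)$ is sent to $\gamma_{\Sigma^+}(\nu^*\rho)$ by $\nu^*\colon\cT(\Sigma)\to\cT(\Sigma^+)$.
\item If $\Sigma$ is flat over $B$ and $\pi$ is an isomorphism over an open set $\XX'$, then $\pi_!\rho=\rho$ on $\XX'$.
\end{enumerate}
\end{lem}

\begin{proof}
The functors $R\pi_*$ and $Rs_!$ and the trace maps commute with base change. So (\ref{duality}) does too, which proves (1). In (2) we compare two morphisms from $R\pi_*\Lambda|_{\XX'}$ to $s^*\cT(\Sigma)|_{\XX'}$. Under (\ref{duality}) for $\XX'$, both correspond to the inclusion $\cT(\Sigma')\to\cT(\Sigma)$. In (3) we compare two morphisms $R\pi_*\Lambda\to s^*\cT(\Sigma^+)$, and both correspond to $\nu^*$. For (4) we may assume by (2) that $\Sigma=\XX$. Then $\tr\circ\gamma_\Sigma$ and the identity of $\Lambda$ both correspond to the trace of $s$.
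\end{proof}

The next proposition says that components contracted to points of $\XX$ play no role in degrees below $2n$. It is the source of the number $2n$ in Theorem \ref{main}.

\begin{prop}\label{points}
Let $F\subset\XX$ be closed and quasi-finite over $B$. Let $\nu\colon\Sigma^+\to\Sigma$ be a proper morphism of families, and write $\Sigma_\circ$ and $\Sigma^+_\circ$ for the parts lying over $\XX_\circ=\XX\setminus F$. Let $\rho\in H^m(\Sigma)$ satisfy $\nu^*\rho=0$, where $m\leq2n-1$. Then there is a class
\[
\theta\in H^m(\XX,\cT(\Sigma_\circ))
\]
which maps to $\gamma_\Sigma(\rho)$ in $H^m(\XX,\cT(\Sigma))$ and to zero in $H^m(\XX,\cT(\Sigma^+_\circ))$.
\end{prop}

\begin{proof}
Since $F$ is quasi-finite over $B$, the complex $Rs_!\Lambda_F$ is a sheaf in degree $0$. For every sheaf $\cG$ on $B$, Poincar\'e duality and the inequality $m<2n$ give
\begin{equation}\label{purity}
H^m_F(\XX,\cG)=\Hom(\Lambda_F,s^*\cG[m])=\Hom(Rs_!\Lambda_F,\cG[m-2n])=0.
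\end{equation}
This has two consequences. First, the restriction $H^m(\XX,\cG)\to H^m(\XX_\circ,\cG)$ is injective for every sheaf $\cG$. Second, taking $\cG=\cT(\Sigma)/\cT(\Sigma_\circ)$, the map
\begin{equation}\label{inj}
H^{m+1}_F(\XX,\cT(\Sigma_\circ))\to H^{m+1}_F(\XX,\cT(\Sigma))
\end{equation}
is injective.

Let $\theta_\circ=\gamma_{\Sigma_\circ}(\rho|_{\Sigma_\circ})\in H^m(\XX_\circ,\cT(\Sigma_\circ))$. By Lemma \ref{formal}(2), its image in $H^m(\XX_\circ,\cT(\Sigma))$ is the restriction of $\gamma_\Sigma(\rho)$. So the boundary of $\theta_\circ$ lies in the kernel of (\ref{inj}), and $\theta_\circ$ extends to a class $\theta$ on $\XX$. The two required properties of $\theta$ can be checked on $\XX_\circ$. There they follow from Lemma \ref{formal}(2) and (3).
\end{proof}

\section{Symmetric unions and an Euler class}\label{unions}

In this section $E=(\Z/2)^a$ with $a\geq1$, and $q=2^a$. The ring $H^*(E)$ is a polynomial ring on $H^1(E)=\Hom(E,\Lambda)$. Hence
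\begin{equation}\label{eta}
\eta=\prod_{0\neq\chi\in H^1(E)}\chi\ \in H^{q-1}(E)
\end{equation}
is nonzero. Let $\Delta$ be the simplex with vertex set $E$, on which $E$ acts by translation. Let $C$ be the simplicial cochain complex of $\partial\Delta$ with coefficients in $\Lambda$. It has one basis vector in degree $|I|-1$ for each subset $I$ with $\emptyset\neq I\subsetneq E$. Let $\varepsilon\colon\Lambda\to C$ be the inclusion of the constants.

\begin{lem}\label{euler}
We have $\varepsilon(\eta)=0$ in $H^{q-1}(E,C)$.
\end{lem}

\begin{proof}
The group $H^*(E,C)$ is the equivariant cohomology of $\partial\Delta$. This space is equivariantly homeomorphic to the unit sphere in the reduced regular real representation of $E$. That representation is the sum of the nontrivial characters, so its mod $2$ Euler class is $\eta$. The Euler class of a vector bundle vanishes on its sphere bundle.
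\end{proof}

We keep the conventions of Section \ref{gysin} and add the following assumptions.
\begin{enumerate}
\item $\widetilde B\to B$ is an $E$-torsor. For $i\in E$ we are given closed subsets $H_i\subset\XX\times_B\widetilde B$, which $E$ permutes by translating the indices.
\item $G$ and $F$ are the closed subsets of $\XX$ with preimages $\bigcup_iH_i$ and $\bigcap_iH_i$. The set $F$ is quasi-finite over $B$.
\item $\Sigma$ is a flat family with a proper $B$-morphism $\pi\colon\Sigma\to\XX$.
\item $\nu\colon\Sigma^+\to\Sigma$ is a proper morphism of families, and it is an isomorphism over $\XX\setminus G$.
\end{enumerate}

\begin{thm}\label{vanishing}
Let $\rho\in H^m(\Sigma)$ satisfy $\nu^*\rho=0$, where $m\leq2n-1$. Then
\[
\eta\cdot\pi_!\rho=0\quad\text{in }H^{m+q-1}(\XX).
\]
\end{thm}

\begin{proof}
With the notation of Proposition \ref{points}, consider the complex of sheaves on $B$
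\[
\cK=\bigl[\cT(\Sigma_\circ)\xrightarrow{\ \nu^*\ }\cT(\Sigma^+_\circ)\bigr],
\]
placed in degrees $0$ and $1$. The class $\theta$ of that proposition lifts to $H^m(\XX,\cK)$. So $\pi_!\rho$ is in the image of $H^m(\XX,\cK)$ under the composite
\[
\cK\to\cT(\Sigma_\circ)\to\cT(\Sigma)\xrightarrow{\ \tr\ }\Lambda.
\]
It is therefore enough to prove that $\eta$ annihilates $H^*(\XX,\cK)$.

Let $\cK_G$ be the complex formed in the same way from the parts of $\Sigma_\circ$ and $\Sigma^+_\circ$ lying over $G$. By (\ref{openclosed}) the restriction $\cK\to\cK_G$ is surjective, and by assumption (4) its kernel is acyclic. So we may replace $\cK$ by $\cK_G$.

For $\emptyset\neq I\subset E$, let $\cK_I$ be the complex on $\widetilde B$ formed from the parts of $\Sigma_\circ\times_B\widetilde B$ and $\Sigma^+_\circ\times_B\widetilde B$ lying over $\bigcap_{i\in I}H_i$. We have removed everything over $F$, so $\cK_E=0$. The sums of the restriction maps give a sequence
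\begin{equation}\label{cech}
0\to\cK_G|_{\widetilde B}\to\bigoplus_{|I|=1}\cK_I\to\bigoplus_{|I|=2}\cK_I\to\cdots\to\bigoplus_{|I|=q-1}\cK_I\to0.
\end{equation}
We check on stalks that it is exact. Let $b$ be a geometric point of $\widetilde B$, and let $D$ be an $n$-dimensional component of the fiber of $\Sigma_\circ$ or $\Sigma^+_\circ$ at $b$. Let $I(D)\subsetneq E$ be the set of $i$ such that $D$ maps into $H_i$. Then $D$ gives a basis vector of $(\cK_I)_b$ exactly when $I\subset I(D)$, and of $(\cK_G)_b$ exactly when $I(D)\neq\emptyset$. So the stalk of (\ref{cech}) is a direct sum over the $D$ with $I(D)\neq\emptyset$. The summand for $D$ is the augmented cochain complex of the simplex with vertex set $I(D)$, which is exact.

Let $\cM$ be the total complex of $\bigoplus_I\cK_I$. The sequence (\ref{cech}) is $E$-equivariant, as there are no signs modulo $2$. So $\cM$ descends to $B$, and $\cK_G\to\cM$ is a quasi-isomorphism. Let $\cC$ be the complex of local systems on $B$ associated with $C$. On $\widetilde B$, the complex $\cK_G\otimes\cC$ has one copy of $\cK_G$ for each $I$ with $\emptyset\neq I\subsetneq E$. Since $\cK_E=0$, the restrictions $\cK_G\to\cK_I$ define an equivariant morphism of complexes $\cK_G\otimes\cC\to\cM$. On $B$ the quasi-isomorphism thus factors as
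\[
\cK_G\xrightarrow{\ 1\otimes\varepsilon\ }\cK_G\otimes\cC\longrightarrow\cM.
\]
In particular $1\otimes\varepsilon$ is injective on $H^*(\XX,\cK_G)$. For $\kappa\in H^*(\XX,\cK_G)$, Lemma \ref{euler} gives
\[
(1\otimes\varepsilon)(\kappa\cup\eta)=\kappa\cup\varepsilon(\eta)=0.
\]
Hence $\kappa\cup\eta=0$.
\end{proof}

\begin{rem}
The nonvanishing of the class (\ref{eta}) is the fact behind the topological Tverberg theorem for prime powers, due to \"Ozaydin, Volovikov and Sarkaria; see \cite{Volovikov,Sarkaria}. It is the reason for taking $q$ to be a power of $2$.
\end{rem}

\section{Sums of squares in real function fields}\label{squares}

We now prove Theorem \ref{main}. The notation for this section is the following.
\begin{enumerate}
\item $m=2n-1$, and $q=2^a$ is the least power of $2$ greater than $4n-4$.
\item $X$ is a smooth integral affine variety with function field $K$, on which $(x_1,\dots,x_n)$ is an \'etale morphism to $\A^n$. Since $K$ is formally real, $X$ has a real point $o$ by the Artin--Lang theorem \cite[Theorem 4.1.2]{BCR}. In particular $X$ is geometrically integral.
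\item $V=V_d$ with $d\geq2q$. The universal polynomial $f$ is a regular function on $X\times V$.
\item $A_1\subset A_2\subset\cdots$ are finite dimensional subspaces with union $\R[X]$. We let $S_l\subset V(\R)$ be the set of polynomials $f_0$ for which there is an identity
\[
f_0P_0^2=P_1^2+\dots+P_m^2,\qquad P_0,\dots,P_m\in A_l,\quad P_0\neq0.
\]
\end{enumerate}
Each $S_l$ is semialgebraic and stable under multiplication by positive numbers. Their union is the set of polynomials in $V(\R)$ that are sums of $m$ squares in $K$.

\begin{prop}\label{empty}
Each $S_l$ has empty interior.
\end{prop}

The proof occupies the next three subsections.

\subsection{A relation on the anisotropic quadric}
Let $Q\subset\PP^m$ be the quadric $u_0^2+\dots+u_m^2=0$. On any projective space we write $h$ for the mod $2$ first Chern class of $\cO(1)$.

\begin{lem}\label{relation}
There are $c_k\in\Lambda$ such that the class
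\[
\Phi(h)=\omega^m+\sum_{1\leq k\leq m/2}c_k\,\omega^{m-2k}h^k\in H^m(\PP^m)
\]
vanishes on $Q$.
\end{lem}

\begin{proof}
The mod $2$ \'etale cohomology of a real variety is the equivariant cohomology of its complex points under complex conjugation; see \cite{Cox} and \cite[\S1]{BW}. The fixed locus $\PP^m(\R)\subset\PP^m(\CC)$ is a closed submanifold of codimension $m$, and conjugation acts by $-1$ on its normal bundle. Its equivariant Thom class defines a class $\mu\in H^m(\PP^m)$. Since $Q(\CC)$ does not meet $\PP^m(\R)$, we have $\mu|_Q=0$. At a real point, $\mu$ restricts to the Euler class of $m$ copies of the sign representation, which is $\omega^m$. By the projective bundle formula, $\mu$ is a polynomial in $\omega$ and $h$. As $h$ vanishes at a point, the coefficient of $\omega^m$ is $1$.
\end{proof}

\subsection{The family of representations}
Suppose that some $S_l$ has nonempty interior. Take a nonzero interior point as the first vector of a basis of $V$, and let $y_1,\dots,y_N$ be the dual coordinates. For some real $\delta>0$, the set $S_l$ contains the cone
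\begin{equation}\label{cone}
y_1>0,\qquad |y_i|<\delta y_1\quad(2\leq i\leq N).
\end{equation}
Order $\R(V)$ so that the independent generators $y_1,y_2/y_1,\dots,y_N/y_1$ are positive infinitesimals, and let $R$ be the real closure. All the $y_i$ are infinitesimal, and the generic point of $V$ satisfies (\ref{cone}) in $R$. By the Tarski--Seidenberg principle \cite[Chapter 5]{BCR}, the universal polynomial satisfies an identity
\begin{equation}\label{identity}
fP_0^2=P_1^2+\dots+P_m^2,\qquad P_i\in R\otimes_\R\R[X],\quad P_0\neq0.
\end{equation}
The coefficients of the $P_i$ lie in a finite extension $L\subset R$ of $\R(V)$. The ring $R\otimes_\R\R[X]$ is a domain and $f\neq0$, so $P_1,\dots,P_m$ are not all zero.

Let $T$ be an integral variety, proper over $V$, with function field $L$. For instance, we can start with the normalization of $V$ in $L$. We attach two varieties to (\ref{identity}). The first is the closure
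\[
\Sigma\subset X\times T\times\PP^m\times\PP^{m-1}
\]
of the graph of the pair of rational maps $[P_0:\dots:P_m]$ and $[P_1:\dots:P_m]$. It is integral, and the projection $\pi\colon\Sigma\to X\times T$ is proper and birational. Write $[v_0:\dots:v_m]\colon\Sigma\to\PP^m$ and $v'\colon\Sigma\to\PP^{m-1}$ for the other projections. On $\Sigma$ we have
\[
fv_0^2=v_1^2+\dots+v_m^2.
\]

For the second variety, let $\Sigma^*\subset\Sigma$ be the open set $f\neq0$. Let $\Xi^*\subset\Sigma^*\times\A^1$ be its \'etale double cover $w^2+f=0$. Since $w$ is invertible on $\Xi^*$, there is a morphism
\[
u=[wv_0:v_1:\dots:v_m]\colon\Xi^*\to Q.
\]
Let $\Xi\subset\Sigma\times\A^1\times Q$ be the reduced closure of its graph. We again write $u$ for the projection $\Xi\to Q$. The morphism $\Xi\to\Sigma$ is proper, because $w$ satisfies a monic equation. Its restriction over $\Sigma^*$ is $\Xi^*$.

The varieties $\Sigma$ and $\Xi$ are reduced, and all their components dominate $T$. So if we blow up $T$, they are replaced by their strict transforms. By the flattening theorem of Raynaud and Gruson \cite[I, 5.2.2]{RG}, we may choose $T$ so that $\Sigma$ and $\Xi$ are flat over $T$. Their nonempty fibers then have dimension $n$. Now define
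\begin{equation}\label{classes}
\rho=\Phi(v'^*h)\in H^m(\Sigma),\qquad \xi=(\pi_!\rho)|_{\{o\}\times T}\in H^m(T).
\end{equation}

\begin{lem}\label{properties}
The class $\rho$ pulls back to zero on $\Xi$. The class $\xi$ equals $\omega^m$ at the generic point of $T$.
\end{lem}

\begin{proof}
The point $[1:0:\dots:0]$ is not on $Q$. So forgetting $u_0$ defines a morphism $\lambda\colon Q\to\PP^{m-1}$ with $\lambda^*h=h|_Q$. The morphisms $\lambda\circ u$ and $v'$ from $\Xi$ to $\PP^{m-1}$ agree on a dense open set, hence everywhere. So the pullback of $\rho$ is $u^*(\Phi(h)|_Q)$, which is zero by Lemma \ref{relation}.

Over a dense open subset of $X\times T$, the morphism $\pi$ is an isomorphism and $v'^*\cO(1)$ is trivial. There $\pi_!\rho=\omega^m$ by Lemma \ref{formal}(4). So $\pi_!\rho-\omega^m$ vanishes at the generic point of the smooth integral $L$-scheme $X_L$. By the theorem of Bloch and Ogus \cite{BO}, the cohomology of each local ring of $X_L$ injects into that of the function field. So $\pi_!\rho-\omega^m$ vanishes at the $L$-point $o$.
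\end{proof}

\subsection{Specialization to products of linear factors}
Let $E=(\Z/2)^a$. Let $W$ be the space of tuples $(\ell_i)_{i\in E}$ of polynomials of degree at most $1$ in $x_1,\dots,x_n$, with $E$ translating the indices. Since $d\geq2q$, we can define
\[
g=\prod_{i\in E}\ell_i,\qquad \phi\colon W\to V,\quad (\ell_i)\mapsto-g^2.
\]
The morphism $\phi$ is invariant and $\phi(0)=0$.

Let $Z_1\subset W$ be the locus where the $\ell_i$ span a space of dimension at most $n-1$. This is the locus of $q\times(n+1)$ matrices of rank at most $n-1$, so its codimension is $2(q-n+1)$. Let $Z_2$ be the union of the fixed spaces of the nonzero elements of $E$. Its codimension is $q(n+1)/2$. Since $q>4n-4\geq4$, we have
\begin{align*}
2(q-n+1)-(m+q-1)&=q-4n+4>0,\\
\tfrac12q(n+1)-(m+q-1)&=\tfrac12(n-1)(q-4)>0.
\end{align*}
So $Z=Z_1\cup Z_2$ has codimension greater than $m+q-1$, and $E$ acts freely on its complement. Define $\widetilde B$ and $B$ by (\ref{base}), and let $\eta$ be the class (\ref{eta}).

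\begin{proof}[Proof of Proposition \ref{empty}]
Assume that $S_l$ has nonempty interior, and make the constructions above. The assumptions of Section \ref{BU} hold. Theorem \ref{nonvanishing} and Lemma \ref{properties} give
\begin{equation}\label{nonzero}
\eta\cdot\xi|_B\neq0.
\end{equation}

We now check the assumptions of Section \ref{unions} for $\XX=X\times B$. The function $g$ is invariant, so it descends to $\XX$, where $f=-g^2$. Let $H_i\subset X\times\widetilde B$ be the zero locus of $\ell_i$. Then $G$ is the zero locus of $g$. Outside $Z_1$ the $\ell_i$ have at most one common zero in $\A^n$. As $X\to\A^n$ is \'etale, $F$ is quasi-finite over $B$.

The base change $\Sigma_B=\Sigma\times_TB$ is a flat family, proper over $\XX$. Let $\Sigma^+\subset\Xi\times_TB$ be the closed subscheme defined by
\[
w=g.
\]
Its fibers over $B$ have dimension at most $n$, and the projection $\nu\colon\Sigma^+\to\Sigma_B$ is proper. Over $\XX\setminus G$, the scheme $\Xi\times_TB$ is the split double cover $w^2=g^2$ of $\Sigma_B$, and $\Sigma^+$ is one of its sheets. So $\nu$ is an isomorphism over $\XX\setminus G$.

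By Lemma \ref{properties}, the class $\rho$ pulls back to zero on $\Sigma^+$. Theorem \ref{vanishing} and Lemma \ref{formal}(1) now show that $\eta\cdot(\pi_!\rho)|_{X\times B}=0$. Restricting to $\{o\}\times B$ gives $\eta\cdot\xi|_B=0$. This contradicts (\ref{nonzero}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A semialgebraic set with empty interior lies in a proper algebraic subset. So (1) follows from Proposition \ref{empty}.

For (2), take $d$ even. Every monomial of degree at most $d$ is a product of two monomials of degree at most $d/2$, and hence a difference of two squares in $V_d(\Q)$. So there are $b_1,\dots,b_N\in\Q[x_1,\dots,x_n]$ whose squares form a basis of $V_d$. The sums of squares
\begin{equation}\label{explicit}
(t_1b_1)^2+\dots+(t_Nb_N)^2,
\end{equation}
with $t_i\in\R\setminus\{0\}$, fill a nonempty open subset of $V_d(\R)$. Such a set is not covered by countably many proper algebraic subsets. By (1), one of these polynomials is not a sum of $2n-1$ squares in $K$.
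\end{proof}

\section{Explicit polynomials, power series and levels}\label{applications}

We finish with the consequences stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main2}]
(1) In Section \ref{squares} take $X=\A^n$, and let $A_l$ consist of the polynomials of degree at most $l$. Then $S_l$ is defined by a formula with rational coefficients. It has empty interior, so by quantifier elimination it lies in the zero set of a nonzero polynomial $\Psi_l$ on $V_d$ with rational coefficients. By the Tarski--Seidenberg principle the same inclusion holds over every real closed field, in particular over a real closure of $k$. If $f\in V_d(k)$ is a sum of $2n-1$ squares in $k(x_1,\dots,x_n)$, then $\Psi_l(f)=0$ for some $l$. So the coefficients of $f$ are algebraically dependent. For the second assertion, take the polynomial (\ref{explicit}) with $t_1,\dots,t_N\in k$ algebraically independent. Its coefficients are obtained from the $t_i^2$ by an invertible rational matrix, so they are algebraically independent too.

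(2) Let $f\in V_d(\R)$ be of the form (\ref{explicit}) and not a sum of $2n-1$ squares in $\R(x_1,\dots,x_n)$. Its homogenization $\widetilde f$ of degree $d$ is a sum of squares. Suppose that $\widetilde fP_0^2=P_1^2+\dots+P_{2n-1}^2$ with power series $P_i$ and $P_0\neq0$. A sum of squares of nonzero real forms is nonzero. So comparing the homogeneous parts of lowest degree gives an identity of the same shape between forms. Setting $x_0=1$ contradicts the choice of $f$.

(3) By Theorem \ref{main} there is a sum of squares $f\in K$ whose shortest representation has $r\geq2n$ terms. By a theorem of Pfister \cite[Chapter XI, Theorem 2.7]{Lam}, the level of $K(\sqrt{-f})$ is the power $2^k$ with $2^k\leq r<2^{k+1}$. Hence $2^k>n$.
\end{proof}

\begin{exm}
Let $d=2q$, and put $t_i=\exp(\sqrt{p_i})$ in (\ref{explicit}), where $p_i$ is the $i$-th prime. These numbers are algebraically independent by the Lindemann--Weierstrass theorem. So the resulting sum of squares is not a sum of $2n-1$ squares in $\R(x_1,\dots,x_n)$. For $5\leq n\leq8$ we have $q=32$, and the polynomial has degree $64$.
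\end{exm}

\begin{rem}
Benoist \cite{Benoist20} proved the upper bound $2^n$ for the field in Theorem \ref{main2}(2). For comparison with (3), the function field of the anisotropic real quadric of dimension $n$ has as its level the largest power of $2$ not exceeding $n+1$. Since levels are powers of $2$, the fields in (3) have at least twice this level unless $n+1$ is a power of $2$.
\end{rem}

\begin{rem}
The proof removes countably many proper algebraic subsets of $V_d$, one for each bound on the degrees of the $P_i$. So it gives no example with rational coefficients, in contrast with the Motzkin polynomial.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Artin}
E.~Artin.
\newblock \"Uber die Zerlegung definiter Funktionen in Quadrate.
\newblock {\em Abh. Math. Sem. Univ. Hamburg}, 5:100--115, 1927.

\bibitem{SGA4}
M.~Artin, A.~Grothendieck, and J.-L. Verdier.
\newblock {\em Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), Tome 3}.
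\newblock Lecture Notes in Math. 305. Springer, 1973.

\bibitem{BBD}
A.~Beilinson, J.~Bernstein, and P.~Deligne.
\newblock Faisceaux pervers.
\newblock {\em Ast\'erisque}, 100:5--171, 1982.

\bibitem{Benoist17}
O.~Benoist.
\newblock On Hilbert's 17th problem in low degree.
\newblock {\em Algebra Number Theory}, 11:929--959, 2017.

\bibitem{BenoistEMS}
O.~Benoist.
\newblock Writing positive polynomials as sums of (few) squares.
\newblock {\em EMS Newsletter}, September 2017.

\bibitem{Benoist20}
O.~Benoist.
\newblock Sums of squares in function fields over Henselian local fields.
\newblock {\em Math. Ann.}, 376:683--692, 2020.

\bibitem{BW}
O.~Benoist and O.~Wittenberg.
\newblock On the integral Hodge conjecture for real varieties, I.
\newblock {\em Invent. Math.}, 222:1--77, 2020.

\bibitem{Bhatt}
B.~Bhatt.
\newblock Cohen--Macaulayness of absolute integral closures.
\newblock arXiv:2008.08070, 2020.

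\bibitem{BO}
S.~Bloch and A.~Ogus.
\newblock Gersten's conjecture and the homology of schemes.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 7:181--201, 1974.

\bibitem{BCR}
J.~Bochnak, M.~Coste, and M.-F. Roy.
\newblock {\em Real algebraic geometry}.
\newblock Ergeb. Math. Grenzgeb. (3) 36. Springer, 1998.

\bibitem{Cassels}
J.~W.~S. Cassels.
\newblock On the representation of rational functions as sums of squares.
\newblock {\em Acta Arith.}, 9:79--82, 1964.

\bibitem{CEP}
J.~W.~S. Cassels, W.~J. Ellison, and A.~Pfister.
\newblock On sums of squares and on elliptic curves over function fields.
\newblock {\em J. Number Theory}, 3:125--149, 1971.

\bibitem{CT}
J.-L. Colliot-Th\'el\`ene.
\newblock The Noether--Lefschetz theorem and sums of 4 squares in the rational function field $\R(x,y)$.
\newblock {\em Compositio Math.}, 86:235--243, 1993.

\bibitem{Cox}
D.~A. Cox.
\newblock The \'etale homotopy type of varieties over $\R$.
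\newblock {\em Proc. Amer. Math. Soc.}, 76:17--22, 1979.

\bibitem{DLP}
Z.~D. Dai, T.~Y. Lam, and C.~K. Peng.
\newblock Levels in algebra and topology.
\newblock {\em Bull. Amer. Math. Soc. (N.S.)}, 3:845--848, 1980.

\bibitem{FL}
W.~Fulton and R.~Lazarsfeld.
\newblock Connectivity and its applications in algebraic geometry.
\newblock In {\em Algebraic geometry}, Lecture Notes in Math. 862, pages 26--92. Springer, 1981.

\bibitem{Grimm}
D.~Grimm.
\newblock Lower bounds for Pythagoras numbers of function fields.
\newblock {\em Comment. Math. Helv.}, 90:365--375, 2015.

\bibitem{Lam}
T.~Y. Lam.
\newblock {\em Introduction to quadratic forms over fields}.
\newblock Graduate Studies in Math. 67. Amer. Math. Soc., 2005.

\bibitem{Pfister67}
A.~Pfister.
\newblock Zur Darstellung definiter Funktionen als Summe von Quadraten.
\newblock {\em Invent. Math.}, 4:229--237, 1967.

\bibitem{PfisterICM}
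A.~Pfister.
\newblock Sums of squares in real function fields.
\newblock In {\em Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 1}, pages 297--300. Gauthier-Villars, 1971.

\bibitem{PfisterBook}
A.~Pfister.
\newblock {\em Quadratic forms with applications to algebraic geometry and topology}.
\newblock London Math. Soc. Lecture Note Ser. 217. Cambridge Univ. Press, 1995.

\bibitem{RG}
M.~Raynaud and L.~Gruson.
\newblock Crit\`eres de platitude et de projectivit\'e.
\newblock {\em Invent. Math.}, 13:1--89, 1971.

\bibitem{Sarkaria}
K.~S. Sarkaria.
\newblock Tverberg partitions and Borsuk--Ulam theorems.
\newblock {\em Pacific J. Math.}, 196:231--241, 2000.

\bibitem{Volovikov}
A.~Yu. Volovikov.
\newblock On a topological generalization of the Tverberg theorem.
\newblock {\em Math. Notes}, 59:324--326, 1996.

\end{thebibliography}
\end{document}
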